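\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\rr}{{\mathbb{R}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\e}{\varepsilon}
\newcommand{\vip}{\vskip.2cm}
\newcommand{\dd}{{\rm d}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cN}{{\mathcal{N}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Fluctuations of the Keller-Segel explosion time]
{Gaussian fluctuations of the explosion time of the supercritical Keller-Segel particle system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a central limit theorem for the explosion time of the planar Keller-Segel particle system, without any cutoff. In the supercritical case, the system of $N$ particles breaks down at a random time $\tau_N$ and the limit equation blows up at a time $T$. We show that $\sqrt N(\tau_N-T)$ converges in law to a nondegenerate centered Gaussian variable, and we identify its variance. The result holds whenever the limit equation blows up through a single bubble at the usual rate. This covers every smooth, rapidly decreasing radial initial density, for every supercritical intensity, and no symmetry is needed in the proof. The main step is to show that the fastest instability of the collapse is the shift in time, with a polynomial gap. We also deduce that the blow-up time of the equation is differentiable with respect to the initial condition.
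\end{abstract}
\maketitle

\section{Introduction and results}

\subsection{The model}
Let $K(x)=-x/|x|^2$ for $x\in\rr^2\setminus\{0\}$ and $K(0)=0$. With the normalization of Tardy \cite{t}, the parabolic-elliptic Keller-Segel equation is
\begin{equation}\label{EDP}
\partial_t f=\frac12\Delta f-\theta\nabla\cdot(f\,K\star f).
\end{equation}
The classical critical mass $8\pi$ corresponds to $\theta=2$. In the whole paper, $\theta>2$ and $f_0$ is a probability density in the Schwartz class. The second moment of $f_t$ decreases at the constant speed $\theta-2$, so the classical solution has a finite lifetime $T$. For $\varphi\in C^2_b(\rr^2)$, we set
$$
H_\varphi(x,y)=K(x-y)\cdot[\nabla\varphi(x)-\nabla\varphi(y)],
$$
which is bounded by $\|\nabla^2\varphi\|_\infty$. Since $\frac{\dd}{\dd t}\la f_t,\varphi\ra=\frac12\la f_t,\Delta\varphi\ra+\frac\theta2\la f_t\otimes f_t,H_\varphi\ra$, the solution has a weak limit $f_T$ as $t\to T$.

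\subsection{Blow-up of the equation}
We introduce the stationary bubble, of mass $2$,
$$
Q(x)=\frac{2}{\pi(1+|x|^2)^2},\qquad Q_\lambda(x)=\lambda^{-2}Q(x/\lambda).
$$

\begin{defi}\label{simple}
We say that $f$ has a simple collapse if the following holds.

(a) There are points $x_t\to x_*$ and scales $\lambda(t)$ such that $\theta\lambda(t)^2f_t(x_t+\lambda(t)\,\cdot)\to Q$ vaguely as $t\to T$. Moreover $\lambda(t)^2=(T-t)\ell(T-t)$, where $\ell$ is slowly varying at $0$ and $\ell(0+)=0$.

(b) The only atom of $f_T$ is $x_*$, and its mass is $2/\theta$.
\end{defi}

This is the scenario discovered by Herrero-Vel\'azquez \cite{hv}, in which $\ell(s)$ is a multiple of $\exp(-\sqrt{2|\log s|})$.

{\it For every $\theta>2$ and every radial $f_0$, the collapse is simple.} This is due to Mizoguchi \cite{m}. In the form given by Buseghin-Collot \cite[Theorem 1.1]{bc}, the result states that $\theta f_t=Q_{\lambda(t)}+\tilde u_t$ with the above rate, where $\lambda(t)^2\|\tilde u_t\|_\infty\to0$ as $t\to T$ and $\sup_{t<T}\|\tilde u_t\|_{L^1(B(0,r))}\to0$ as $r\to0$.

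Without symmetry, (a) is the behavior established for an open set of data by Collot-Ghoul-Masmoudi-Nguyen \cite{cgmn}. When $\theta<4$, (b) follows from (a), because the atoms of $\theta f_T$ have masses in $2\mathbb N$, see Chen-Li-Wang \cite{clw}.

\subsection{The particle system}
We consider
\begin{equation}\label{EDS}
X^{i,N}_t=X^{i,N}_0+B^i_t+\frac\theta N\sum_{j=1}^N\int_0^tK(X^{i,N}_r-X^{j,N}_r)\dd r,\qquad
\mu^N_t=\frac1N\sum_{i=1}^N\delta_{X^{i,N}_t},
\end{equation}
where the $X^{i,N}_0$ are i.i.d. with law $f_0$, and the $B^i$ are independent planar Brownian motions, independent of the initial positions. For $I\subset\{1,\dots,N\}$, the dispersion of the particles indexed by $I$ is
$$
R_I(t)=\frac1{2|I|}\sum_{i,j\in I}|X^{i,N}_t-X^{j,N}_t|^2 .
$$
By Fournier-Jourdain \cite[Theorem 7 and Lemma 14]{fj}, see also \cite{t}, for $N\geq5$ there is a solution to \eqref{EDS} on $[0,\tau_N)$, where
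$$
\tau_N=\lim_{\e\to0}\inf\Big\{t\geq 0:\min_{|I|=3}R_I(t)\le\e\Big\},
$$
and the particles are pairwise distinct for a.e. $t<\tau_N$. We work with any such solution and call $\tau_N$ the explosion time. It is defined through triples, but it involves a positive fraction of the particles, see Lemma \ref{collision}.

\subsection{Fluctuations of the explosion time}
The variance of $\tau_N$ is described by a singular solution of the adjoint linearized equation.

\begin{thm}\label{thmPsi}
Assume that $f$ has a simple collapse. There is a smooth solution $\Psi$ on $[0,T)\times\rr^2$ to
\begin{equation}\label{dual}
\partial_t\Psi_t(x)+\frac12\Delta\Psi_t(x)+\theta\int_{\rr^2}H_{\Psi_t}(x,y)f_t(y)\dd y=0
\end{equation}
such that $\la\partial_tf_t,\Psi_t\ra=1$ for all $t<T$ and $\sup\Psi_t-\inf\Psi_t\le C_\delta(T-t)^{1-\delta}$ for all $\delta>0$. It is unique up to an additive constant, and $\nabla\Psi$ is bounded.
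\end{thm}

A sequence of events holds {\it with overwhelming probability} (w.o.p.) if the complements have probability $O(N^{-D})$ for every $D>0$. Here is our main result.

\begin{thm}\label{main}
Let $\theta>2$ and assume that $f$ has a simple collapse, which is always the case if $f_0$ is radial.

\vip
(i) As $N\to\infty$, $\sqrt N(\tau_N-T)$ goes in law to a centered Gaussian variable with variance
$$
\Sigma^2=\la f_0,\Psi_0^2\ra-\la f_0,\Psi_0\ra^2+\int_0^T\la f_t,|\nabla\Psi_t|^2\ra\dd t\in(0,\infty).
$$

(ii) More precisely, there is $\gamma>0$ such that $|\tau_N-T+Z_N|\le N^{-1/2-\gamma}$ w.o.p., where
$$
Z_N=\la\mu^N_0-f_0,\Psi_0\ra+\frac1N\sum_{i=1}^N\int_0^{T\land\tau_N}\nabla\Psi_t(X^{i,N}_t)\cdot\dd B^i_t .
$$

(iii) If $0<\delta<\kappa<1/2$, then w.o.p., for all $t\le T-N^{-1/2+\kappa}$,
$$
\sup_{|k|\le N^4}|\la\mu^N_t-f_t,e^{ik\cdot x}\ra|\le\frac{N^{-1/2+\delta}}{T-t}.
$$
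\end{thm}

By (iii), the mean-field approximation resolves the collapsing bubble almost until the window in which $\tau_N$ fluctuates. The next statement explains the meaning of $\Psi$: it is minus the derivative of the blow-up time.

\begin{thm}\label{thmdiff}
Assume that $f$ has a simple collapse. Let $g_0$ be a probability density in the Schwartz class, let $T(g_0)$ be the blow-up time of \eqref{EDP} starting from $g_0$, and set $\e=\int(1+|x|)|g_0-f_0|\dd x$. Then, as $\e\to0$,
$$
T(g_0)=T-\la g_0-f_0,\Psi_0\ra+O(\e^{1+2\gamma}).
$$
\end{thm}

\subsection{Comparison with available results and comments}
For the system \eqref{EDS}, convergence of the empirical measure along subsequences was obtained by Fournier-Jourdain \cite{fj} when $\theta<1/2$ and by Tardy \cite{t} when $\theta\le2$. In the critical case, it is shown in \cite{t} that $\tau_N\to\infty$. Quantitative results for subcritical intensities on the torus are due to Bresch-Jabin-Wang \cite{bjw} and Chodron de Courcel-Rosenzweig-Serfaty \cite{crs}. Olivera-Richard-Toma\v sevi\'c \cite{ort} allow any $\theta$, for a smoothed kernel and on compact subsets of $[0,T)$. Gaussian fluctuations of the empirical measure around a regular solution are known for some singular kernels, see Wang-Zhao-Zhu \cite{wzz}. None of these works concerns the behavior at the singular time.

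\vip
For fixed $N$, Fournier-Tardy \cite{ft} continue the process beyond $\tau_N$ through Dirichlet forms, until a cluster forms which can no longer separate, and they classify the collisions. See also Tardy \cite{t2}. Our upper bound on $\tau_N$ only uses the It\^o formula \eqref{ito} and the fact that the particles are distinct at a.e. time. Hence Theorem \ref{main} also holds for the lifetime of any continuation with these two properties.

\vip
A law of large numbers for an explosion time was proved by Franco-Groisman \cite{fg} for a reaction-diffusion model. For the equation \eqref{EDP}, continuity of the blow-up time near the stable collapse is shown in \cite{cgmn}. Lipschitz dependence is obtained by Collot-Zhang \cite{cz} in dimension at least three, where the blow-up is self-similar. In the plane it is not. The density is of order $\lambda^{-2}\gg(T-t)^{-1}$, so the Gronwall lemma loses more than any power of $T-t$, while a central limit theorem requires the exact power.

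\vip
We borrow several tools. Weighted bounds modulo the kernel, proved by rescaling and contradiction, are a standard part of the gluing method, see D\'avila-del Pino-Dolbeault-Musso-Wei \cite{ddd}. The quadratic form of the appendix is that of Rapha\"el-Schweyer \cite{rs}. Lemma \ref{bilinear} is a simple version of the commutator estimate of Serfaty \cite{s}. Localized second moments go back to Nagai \cite{n}, and the notation $\prec$ for random variables comes from Erd\H os-Knowles-Yau \cite{eky}.

\vip
We do not treat collapses with several bubbles, and we say nothing about later times. When two points blow up simultaneously, one expects the minimum of two Gaussian variables, so some condition like (b) should be necessary.

\subsection{Main a priori estimate}
For $t'\le t<T$, let $P_{t',t}\varphi$ be the value at time $t'$ of the bounded solution to \eqref{dual} which equals $\varphi$ at time $t$. We set $\osc\varphi=\inf_{b\in\rr}\|\varphi-b\|_\infty$ and $\pi_t(\varphi)=\la\partial_tf_t,\varphi\ra$. Since $\partial_tf$ solves the linearized equation,
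\begin{equation}\label{inv}
\pi_{t'}(P_{t',t}\varphi)=\pi_t(\varphi).
\end{equation}
In the whole paper,
$$
s=T-t,\qquad s'=T-t',\qquad\Lambda=s'/s .
$$
We write $A\lesssim B$ if $A\le CB$, and $A\prec B$ if $A\le C_\delta s^{-\delta}B$ for every $\delta>0$. Constants may depend on $\theta$ and $f_0$.

\begin{prop}\label{lin}
Assume that $f$ has a simple collapse. There is $c\in(0,1/2]$ such that for all $0\le t'\le t<T$ and all bounded $\varphi$,
$$
\osc P_{t',t}\varphi\prec\Lambda\osc\varphi,\qquad\hbox{and}\qquad
\osc P_{t',t}\varphi\prec\Lambda^{1-c}\osc\varphi\quad\hbox{if }\ \pi_t(\varphi)=0 .
$$
\end{prop}

Let us explain how this is used. By the first bound, the error $\mu^N_t-f_t$ has size $N^{-1/2}/s$, so it stays small as long as $s\gg N^{-1/2}$. By the second one, its leading part is $Z_N\partial_tf_t$. We therefore stop at $s=N^{-1/4}$, and from then on we compare $\mu^N_t$ with $f_{t+h}$, where $h\simeq Z_N$. This gains a power of $N$. The new comparison survives until the remaining lifetime of $f_{\cdot+h}$ is much smaller than $N^{-1/2}$. A localized second moment then forces the particles to explode.

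\subsection{Plan of the paper}
Section \ref{basic} collects some properties of $f$. Sections \ref{nonrad} and \ref{rad} deal with non-radial and radial perturbations. They are combined in Section \ref{seclin}, where we prove Proposition \ref{lin} and Theorem \ref{thmPsi}. Section \ref{secstab} contains the stability estimate for the particle system, and Section \ref{secexp} the proofs of Theorems \ref{main} and \ref{thmdiff}. A Liouville lemma is proved in the appendix.

\section{The limit equation and some basic properties}\label{basic}

From now on $f$ has a simple collapse and $u=\theta f$, so that $\partial_tu=\frac12\Delta u-\nabla\cdot(uK\star u)$. Replacing $\lambda$ by an equivalent function \cite[Theorem 1.8.2]{bgt}, we assume that it is smooth and decreasing, that $\lambda^2\le s/4$ and that $(\lambda^2)'\to0$ as $t\to T$. Slow variation gives $s^{1/2}\prec\lambda$. We set
$$
\rho=(\lambda(t)^2+|x|^2)^{1/2},\qquad \cL_gw=\frac12\Delta w-\nabla\cdot(w\,K\star g+g\,K\star w).
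$$
The adjoint of $\cL_g$ is $\varphi\mapsto\frac12\Delta\varphi+\int H_\varphi(\cdot,y)g(y)\dd y$. Let $U_{t,t'}$ be the propagator of $\partial_tw=\cL_uw$ on the space $L^1_0$ of integrable functions with zero integral. Its adjoint is $P_{t',t}$, and $\osc$ is the dual norm of $L^1_0$.

Fix a smooth, radial, nonincreasing, compactly supported function $\chi_0$ equal to $1$ near $0$, and put $\zeta(x)=x\chi_0(x)$. Then $\int Q\nabla\zeta=-\int\zeta\otimes\nabla Q$ is a positive multiple of the identity.

\begin{lemma}\label{shape}
There is a $C^1$ curve $a:[0,T)\to\rr^2$, tending to $x_*$, such that $v_t=u_t(a(t)+\cdot)$ satisfies:

(i) $|\nabla^kv|\le C_k\rho^{-2-k}$ on $[0,T)\times\rr^2$ for all $k\ge0$;

(ii) $\rho^2|v_t(x)-Q_\lambda(x)|+\big|\int_{B(0,|x|)}(v_t-Q_\lambda)\big|\to0$ as $\rho\to0$;

(iii) $\int v_t(x)\zeta(x/\lambda)\dd x=0$ for $t$ close to $T$.
\end{lemma}

\begin{proof}
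We use the $\e$-regularity theorem, see Suzuki \cite{su} and \cite{clw}: there is $\e_0>0$ such that $u_t(B(x,r))\le\e_0$ and $r^2\le t$ imply $|\nabla^ku_t(x)|\le C_kr^{-2-k}$.

First take $a(t)=x_t$. By (a) and (b), the mass of $v_t$ in $\{A\lambda\le|x|\le1/A\}$ tends to $0$ when $t\to T$ and then $A\to\infty$. Using also (a) for $|x|\le A\lambda$ and (b) for $|x|\ge1/A$, we find $r_0>0$ such that every ball $B(x,r_0(\rho\land1))$ has $v_t$-mass at most $\e_0$ for $t$ close to $T$. This gives (i) on bounded sets. Away from $x_*$, $u$ solves a linear parabolic equation whose coefficients are bounded with all their derivatives up to time $T$. So the rapid decay of $u_0$ and of its derivatives is preserved, and (i) holds everywhere. Since $\|v_t-Q_\lambda\|_{L^1(B(0,r))}\to0$ as $(t,r)\to(T,0)$, (ii) follows from (i) by interpolation.

Finally, the map $b\mapsto\int u_t(x)\zeta((x-x_t)/\lambda-b)\dd x$ converges in $C^1_{loc}$ to $b\mapsto\int Q\zeta(\cdot-b)$, which has a nondegenerate zero at $b=0$. The implicit function theorem gives a $C^1$ curve $a(t)=x_t+o(\lambda)$ satisfying (iii). This change of center preserves (i) and (ii).
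\end{proof}

We denote by $\bar g$ the average of $g$ over the rotations around $0$, and call $g$ {\it non-radial} if $\bar g=0$. Points (i) and (ii) also hold for $\bar v$. From (i), the conservation of mass and the equation,
\begin{equation}\label{conseq}
|K|\star v+|K|\star\bar v\lesssim\rho^{-1},\qquad\|\nabla v\|_1\lesssim\lambda^{-1},\qquad
\|\partial_t^ju\|_1\lesssim\lambda^{-2j}\quad(j=1,2).
\end{equation}

\begin{lemma}\label{smooth}
If $0<t-t'\le2\lambda(t')^2$, then $\osc P_{t',t}\varphi\lesssim\osc\varphi$, $\|U_{t,t'}w\|_\infty\lesssim(t-t')^{-1}\|w\|_1$ and, for $k\ge1$,
$$
\|\nabla^kP_{t',t}\varphi\|_\infty\le C_k\min\Big\{(t-t')^{-k/2}\osc\varphi,\ \sum_{j=1}^k\lambda(t)^{j-k}\|\nabla^j\varphi\|_\infty\Big\}.
$$
The same holds when $u$ is replaced by $\bar v$ in the definition of the propagators.
\end{lemma}

\begin{proof}
Rescale space by $\lambda(t')$ and time by $\lambda(t')^2$. By Lemma \ref{shape}, the rescaled background $g$ is such that $\nabla^jg$ is bounded in $L^1\cap L^\infty$ for each $j$, so that $|K|\star|\nabla^jg|$ is bounded. Hence the $C^k$ norm of $\int H_\varphi(\cdot,y)g(y)\dd y$ is controlled by that of $\nabla\varphi$, and $\|wK\star g+gK\star w\|_p\lesssim\|w\|_1+\|w\|_p$ for $p\in[1,\infty]$. We thus have a first order perturbation of the heat equation on a time interval of length at most $2$. The bounds follow from the Duhamel formula.
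\end{proof}

\section{Non-radial perturbations}\label{nonrad}

Given $t'$ close to $T$, we set $R=s'/\lambda(t')$. Then $R\to0$ and $\sqrt{s'}/R\to0$ as $t'\to T$. At any time of $[t',T)$, we put $\varrho=\rho\land R$ and, for a function $z$ and a vector field $F$,
$$
\|z\|_*=\|\varrho^{1/2}z\|_\infty+R^{-3/2}\|z\|_1,\qquad[F]=\|\varrho^{3/2}F\|_\infty .
$$
We study non-radial solutions, locally bounded in time with values in $L^1\cap L^\infty$, to
\begin{equation}\label{mod}
\partial_tz=\cL_{\bar v}z+\beta(t)\cdot\nabla\bar v+\nabla\cdot F,\qquad\int z_t(x)\zeta(x/\lambda)\dd x=0,
\end{equation}
where $\beta(t)\in\rr^2$ is determined by the constraint.

We have $|K(x-y)-K(-y)|=|x|/(|y||x-y|)$. Splitting the integrals at distance $2R$, we find
$$
|K\star z|\lesssim R^{1/2}\|z\|_*,\qquad|K\star z(x)-K\star z(0)|\lesssim\varrho^{1/2}\|z\|_* .
$$
With $\zeta_\lambda=\zeta(\cdot/\lambda)$, the time derivative of the constraint is
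$$
\int z\Big(\partial_t+\frac12\Delta+K\star\bar v\cdot\nabla\Big)\zeta_\lambda+\int\big(\bar v(K\star z-\beta)-F\big)\cdot\nabla\zeta_\lambda=0 .
$$
Since $\lambda\int\bar v\nabla\zeta_\lambda$ tends to an invertible matrix, $|\beta-K\star z(0)|\lesssim\lambda^{1/2}(\|z\|_*+[F])$. Thus
\begin{equation}\label{field}
|K\star z-\beta|\lesssim\varrho^{1/2}(\|z\|_*+[F]),\qquad|\beta|\lesssim R^{1/2}(\|z\|_*+[F]).
\end{equation}

\begin{prop}\label{nr}
There is $C$ such that for $t'$ close enough to $T$, all $t\in[t',T)$ and any non-radial solution to \eqref{mod},
$$
\sup_{[t',t]}\|z\|_*\le C\|z_{t'}\|_*+C\sup_{[t',t]}\Big([F]+\sqrt{s'}R^{-3/2}\|F\|_1\Big).
$$
\end{prop}

\begin{proof}
Otherwise there is a sequence of solutions, with $t'\to T$, for which the left-hand side equals $1$ while the quantities on the right-hand side tend to $0$. We omit the index of the sequence.

\vip
{\it Step 1.} We locate the scale at which the norm is attained. Write $\partial_tz=\frac12\Delta z-\nabla\cdot G$, with $G=zK\star\bar v+\bar v(K\star z-\beta)-F$. By \eqref{conseq} and \eqref{field},
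$$
|G|\lesssim\varrho^{-3/2},\qquad\|G\|_1\lesssim R^{1/2}+\|F\|_1 .
$$
The Duhamel formula gives $\sup_{[t',t]}R^{-3/2}\|z\|_1\le o(1)+C\sqrt{s'}/R\to0$. So there is $(t_1,x_1)$ such that $r^{1/2}|z(t_1,x_1)|\ge1/2$, where $r=\varrho(t_1,x_1)$.

The function $\varrho$ is nonincreasing in time. For $0<p<2$, Gaussian averages of $\varrho^{-p}$ centered at $x$ are bounded by $C\varrho(x)^{-p}$. Hence the Duhamel formula also gives, for $t''\in[t',t]$,
\begin{equation}\label{early}
\varrho^{1/2}|z(t'',x)|\le o(1)+C\sqrt{t''-t'}/\varrho .
\end{equation}
Consequently $r^2\lesssim t_1-t'\le s'$. In particular $r/R\to0$ and $r=\rho(t_1,x_1)$.

\vip
{\it Step 2.} We rescale, considering $(\sigma,x)\mapsto r^{1/2}z(t_1+r^2\sigma,rx)$ for $\sigma\le0$. Along a subsequence, $\lambda(t_1)/r\to\mu\in[0,1]$. Since $(\lambda^2)'\to0$, we also have $\lambda(t_1+r^2\sigma)/r\to\mu$ locally uniformly in $\sigma$.

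The rescaled fluxes are locally bounded, away from the origin if $\mu=0$. By parabolic regularity, we can extract a locally uniform limit $Z$ with $|Z|\le(\mu^2+|x|^2)^{-1/4}$. We have $Z(0,x)\ne0$ at some point such that $\mu^2+|x|^2=1$. If the rescaled initial times stay bounded, then $Z$ vanishes at the limiting initial time by \eqref{early}, and we extend it by $0$ to earlier times. So $Z$ is defined for all $\sigma\le0$. Its equation is given by Lemma \ref{shape}-(ii).

\vip
{\it Step 3.} If $\mu=0$, then $\partial_\sigma Z=\frac12\Delta Z+2|x|^{-2}x\cdot\nabla Z$ for $x\ne0$. Let $Y$ be the diffusion with this generator, starting from $x\neq 0$. Then $|Y|$ is a Bessel process of dimension $6$. It tends to infinity, and $\sup_h|Y_h|^{-1/2}$ is integrable. Thus $|Z(\sigma,x)|=|\E[Z(\sigma-h,Y_h)]|\le\E[|Y_h|^{-1/2}]\to0$ as $h\to\infty$, a contradiction.

\vip
{\it Step 4.} If $\mu>0$, we rescale once more to have $\mu=1$. The contribution of $\{|y|>A\}$ to the rescaled version of $K\star z(x)-K\star z(0)$ is $O(|x|(A^{-1/2}+(r/R)^{1/2}))$, so this field passes to the limit. The rescaled version of $\beta-K\star z(0)$ is bounded and has a weak limit. Therefore $Z$ satisfies the assumptions of Lemma \ref{liouville}. It vanishes, again a contradiction.
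\end{proof}

A first consequence is that $v$ becomes radial at a polynomial rate.

\begin{lemma}\label{asrad}
Let $z=v-\bar v$. For $t$ close to $T$, we have $|z|\lesssim(\rho\land1)^{-1/2}$ and $|a'|+|K|\star|z|\lesssim1$.
\end{lemma}

\begin{proof}
We take the non-radial part of $\partial_tv=\frac12\Delta v-\nabla\cdot(v(K\star v-a'))$. This shows that $z$ solves \eqref{mod} with $\beta=a'$, where $-F$ is the field $z(K\star z-\beta)$ minus its average over rotations. By Lemma \ref{shape}, $\sup_{t\ge t'}\|\varrho^2z_t\|_\infty\to0$ as $t'\to T$. So \eqref{field} gives $[F]\le o(1)(\|z\|_*+[F])$ and $\|F\|_1\lesssim R^{1/2}\|z\|_*$. For a fixed $t'$ close to $T$, the terms involving $F$ in Proposition \ref{nr} can be absorbed. Hence $\|z_t\|_*$ is bounded on $[t',T)$, and the claims follow, using \eqref{field} for $a'$.
\end{proof}

\section{Radial perturbations}\label{rad}

Let $\bar P_{t',t}$ be the adjoint propagator associated with $\cL_{\bar v}$, acting on bounded radial functions.

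\begin{prop}\label{radial}
There is $c\in(0,1/2]$ such that for $t'$ close enough to $T$ and $t\in[t',T)$, we have $\osc\bar P_{t',t}\varphi\prec\Lambda\osc\varphi$ for all bounded radial $\varphi$. Moreover, $\osc\bar P_{t',t}\varphi\prec\Lambda^{1-c}\osc\varphi$ on a subspace of codimension at most one.
\end{prop}

\begin{proof}
Assume $\osc\varphi=1$ and set $\varphi_{t''}=\bar P_{t'',t}\varphi$. By Lemma \ref{smooth}, we may assume that $s'\ge s_0:=s+\lambda(t)^2$.

\vip
{\it Step 1.} We reduce to a one-dimensional diffusion. Let $r=|x|$, $y=r^2$, $m=\int_{B(0,r)}\bar v$ and $\xi=r^{-1}\partial_r\varphi$. The equation is
$$
-\partial_t\varphi=\frac12\Delta\varphi-\frac mr\partial_r\varphi+\cN,\qquad\cN=\log|\cdot|\star\nabla\cdot(\bar v\nabla\varphi),
$$
and $\partial_r\cN=2\pi\bar v\,\partial_r\varphi=\xi\,\partial_rm$. In particular $\osc\cN\le\theta\|\xi\|_\infty$, so the maximum principle gives
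\begin{equation}\label{oscxi}
\osc\varphi_{t'}\le C+\theta\int_{t'}^{T-s_0}\|\xi_{t''}\|_\infty\dd t''.
\end{equation}
When we differentiate the equation in $r$, the two terms containing $\partial_rm$ cancel. We get
$$
-\partial_t\xi=2y\,\partial_y^2\xi+(4-2m)\partial_y\xi .
$$
This is the backward equation of $\dd Y=2\sqrt Y\dd W+(4-2m)\dd t$. So $\|\xi\|_\infty$ does not increase when we go backward in time. For a function $g$ of $y\geq 0$, considered at time $T-\sigma$, we set
$$
|g|_\sigma=\sup_{y\ge0}(1+y/\sigma)^{1/2}|g(y)|+\sigma\|\partial_yg\|_\infty .
$$
By Lemma \ref{smooth}, at time $T-s_0$ we have $|\xi|\lesssim\lambda^{-2}(1+r/\lambda)^{-1}$ and $|\partial_y\xi|\lesssim\|\nabla^4\varphi\|_\infty\lesssim\lambda^{-4}$. Thus $|\xi_{T-s_0}|_{s_0}\prec1/s$, and \eqref{oscxi} proves the first claim.

\vip
{\it Step 2.} We check that for all $h>0$,
\begin{equation}\label{lip}
\|\partial_y\xi_{t''-h}\|_\infty\le\|\xi_{t''}\|_\infty/h .
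\end{equation}
Run two independent copies of $Y$ from $y_1<y_2$ until they meet, and let $\Delta_\sigma$ be their difference after time $\sigma$. Its drift is nonpositive because $m$ is nondecreasing in $y$, and its bracket grows at rate at least $4\Delta_\sigma$. By the It\^o formula, $1-\exp(-\Delta_\sigma/(2(h-\sigma)))$ is a supermartingale. So the copies fail to meet within time $h$ with probability at most $(y_2-y_1)/(2h)$, whence \eqref{lip}.

\vip
{\it Step 3.} Fix $D\ge4$. We consider $Y$ on $[T-D\sigma,T-\sigma]$, and we measure both $Y$ and time in units of $D\sigma$. We claim that as $\sigma\to0$, it converges in law to the squared Bessel process $Y^0$ of dimension $0$, uniformly for starting points in compact sets.

Indeed, the drift $4-2m$ is bounded and nonincreasing in $y$. By Lemma \ref{shape}-(ii) and since $\lambda^2=o(s)$, it tends to $0$ locally uniformly on $\{y>0\}$. So the laws are tight, and any limit solves $\dd Y=2\sqrt Y\dd W+\alpha_t\dd t$, where $\alpha$ is bounded, nonnegative, and vanishes when $Y>0$. The drift of $(Y+\e)\log(Y+\e)$ is then $2Y/(Y+\e)+(1+\log\e)\alpha_t$. Taking expectations and letting $\e\to0$ shows that $\alpha=0$.

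\vip
{\it Step 4.} Let $S$ be the map sending $\xi_{T-\sigma}$ to $\xi_{T-D\sigma}$. We show that there are $D$ and $C_0$ such that, for $\sigma$ small enough,
\begin{equation}\label{step}
|Sg|_{D\sigma}\le C_0|g(0)|+\frac14|g|_\sigma,\qquad|Sg(0)-g(0)|\le\frac1{8C_0}|g|_\sigma .
\end{equation}
Let $|g|_\sigma=1$. In the units of Step 3, $g$ is $D$-Lipschitz and $|g(y)|\le(1+Dy)^{-1/2}$. Starting from $y$, $Y^0_h$ is the sum of a Poisson number, with mean $y/(2h)$, of independent exponential variables with mean $2h$. Hence for $h\in[1/4,1]$,
$$
|\E_y[g(Y^0_h)]|\le e^{-y/2}|g(0)|+CD^{-1/2}(1+y)^{-1/2},
$$
with $C$ independent of $D$. By Step 3, the same bound holds for $Y$ on compact sets of $y$, up to an error tending to $0$ with $\sigma$, uniformly in $g$. For large $y$, the Chebyshev inequality gives $|\E_y[g(Y_h)]|\le(Dy/2)^{-1/2}+C/y$. So, at both times $T-D\sigma/2$ and $T-D\sigma$, the solution is bounded by $C(|g(0)|+D^{-1/2}+o(1))(1+y)^{-1/2}$. Together with \eqref{lip}, this gives the first inequality for $D$ large. The second follows from Step 3, since $Y^0$ stays at $0$ when it starts there.

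\vip
{\it Step 5.} We conclude. Let $s_j=D^js_0$, let $n$ be maximal with $s_n\le s'$, and put $g_j=\xi_{T-s_j}$. We consider the subspace of those $\varphi$ for which $g_n(0)=0$.

If $|g_j(0)|\ge|g_j|_{s_j}/(4C_0)>0$, then \eqref{step} gives $|g_{j+1}|_{s_{j+1}}\le2C_0|g_j(0)|$ and $|g_{j+1}(0)|\ge|g_j(0)|/2$. So the same property holds for $j+1$, and then for $n$, which is excluded. Therefore $|g_j(0)|\le|g_j|_{s_j}/(4C_0)$ for all $j$, and \eqref{step} gives $|g_{j+1}|_{s_{j+1}}\le|g_j|_{s_j}/2$. By \eqref{oscxi},
$$
\osc\varphi_{t'}\prec\sum_{j=0}^n(D/2)^j\lesssim\Lambda^{1-c},\qquad c=\frac{\log2}{\log D}.\qedhere
$$
\end{proof}

\section{The linearized equation}\label{seclin}

\begin{lemma}\label{long}
For $t'$ close enough to $T$ and $\Lambda\le s^{-1/20}$, we have $\osc P_{t',t}\varphi\prec\Lambda\osc\varphi$ for all bounded $\varphi$. Moreover, $\osc P_{t',t}\varphi\prec\Lambda^{1-c}\osc\varphi$ on a subspace $\cH$ of codimension at most one.
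\end{lemma}

\begin{proof}
By Lemma \ref{smooth}, we may assume that $t-t'\ge2\lambda(t')^2$. We work in the frame centered at $a(\cdot)$, which changes no norm. There, $U$ is the propagator of $\cL=\cL_v+a'\cdot\nabla$, and $\nabla v$ is an exact solution. Let $\cM=\sup_{t''\in[t',t]}\|U_{t,t''}\|_{L^1_0\to L^1_0}$, which is finite, and $z=v-\bar v$.

\vip
{\it Step 1.} We build an approximate solution. Take $w_0\in L^1_0$ of norm $1$, and set $t_1=t'+\lambda(t')^2$ and $w=U_{t_1,t'}w_0$. Then $\|w\|_1\lesssim1$ and $\|w\|_\infty\prec1/s'$.

Let $g$ solve $\partial_tg=\cL_{\bar v}g$ with $g_{t_1}=\bar w$. By Proposition \ref{radial} and duality, $\|g\|_1\prec\Lambda$ on $[t_1,t]$.

Choose $b_1\in\rr^2$ such that $\omega_{t_1}=w-\bar w+b_1\cdot\nabla\bar v_{t_1}$ satisfies the constraint in \eqref{mod}. Then $|b_1|\lesssim\lambda(t_1)$. Let $(\omega,\beta)$ solve the linear problem \eqref{mod} from time $t_1$ with $F=0$, and set $b=b_1+\int_{t_1}^\cdot\beta$. Here $s'^{1/2}\lesssim R\prec s'^{1/2}$, so $\|\omega_{t_1}\|_*\prec s'^{-3/4}$. Proposition \ref{nr} and \eqref{field} give
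$$
\|\omega\|_1\prec1,\qquad|\beta|\prec s'^{-1/2},\qquad|b|\prec s'^{1/2}.
$$
We put $\tilde w=g+\omega-b\cdot\nabla v$. By \eqref{conseq},
\begin{equation}\label{half}
\|\tilde w_t-g_t\|_1\prec\Lambda^{1/2}.
\end{equation}

{\it Step 2.} We estimate the error. We have $w-\tilde w_{t_1}=b_1\cdot\nabla z_{t_1}$ and
$$
(\partial_t-\cL)\tilde w=\nabla\cdot F-\beta\cdot\nabla z,\qquad F=(g+\omega)(K\star z-a')+z\,K\star(g+\omega).
$$
By Lemma \ref{asrad}, $\|F\|_1\prec\Lambda$. We cut $z$ smoothly at $|x|=s^{1/4}$. By Lemmas \ref{asrad} and \ref{shape}, this gives $z=z_1+z_2$ with $\|z_1\|_1\lesssim s^{3/8}$ and $\|\nabla z_2\|_1\lesssim s^{-1/4}$. By Lemma \ref{smooth} and duality, for any vector field $G$,
$$
\|U_{t,t''}\nabla\cdot G\|_1\prec\cM\big((t-t'')^{-1/2}+s^{-1/2}\big)\|G\|_1 .
$$
The integral over $t''\in[t_1,t]$ of the factor in parentheses is $O(\Lambda s^{1/2})$. So the Duhamel formula gives
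\begin{align*}
\|U_{t,t'}w_0-\tilde w_t\|_1\prec{}&\cM s'^{1/2}\big(s^{-1/2}s^{3/8}+s^{-1/4}\big)+\cM\Lambda^2s^{1/2}\\
&+\cM s'^{-1/2}\big(\Lambda s^{1/2}s^{3/8}+s's^{-1/4}\big)\ \lesssim\ \cM\Lambda^2s^{1/4}.
\end{align*}

{\it Step 3.} The above applies to every starting time in $[t',t]$, so $\cM\prec\Lambda+\cM s^{3/20}$. Hence $\cM\prec\Lambda$ for $t'$ close to $T$, which is the first claim. Since $\Lambda^3s^{1/4}\le1$, \eqref{half} now gives $\|U_{t,t'}w_0-g_t\|_1\prec\Lambda^{1/2}$. By duality,
$$
\osc\big(P_{t',t}\varphi-P_{t',t_1}\bar P_{t_1,t}\bar\varphi\big)\prec\Lambda^{1/2}\osc\varphi .
$$
We take for $\cH$ the set of $\varphi$ such that $\bar\varphi$ lies in the subspace given by Proposition \ref{radial}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
{\it Step 1.} We cut $[t',t]$ at the times $T-s_j$, where $s_0=s$ and $s_{j+1}=s_j^{19/20}$, as long as Lemma \ref{long} applies. On the remaining interval, which stays away from $T$, the propagator is bounded by Lemma \ref{smooth}. There are $O(\log|\log s|)$ pieces, and $\sum_j|\log s_j|\le20|\log s|$. So the product of the losses $C_\delta s_j^{-\delta}$ is $O(s^{-21\delta})$. This proves the first bound.

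\vip
{\it Step 2.} We show that there is a function $\chi_t$ with
\begin{equation}\label{chit}
\pi_t(\chi_t)=1\qquad\hbox{and}\qquad\osc\chi_t\prec s .
\end{equation}
By duality, this amounts to $1\prec s\|\partial_tu_t\|_1$. The bubbles at times $t$ and $T-s/4$ have scales in ratio $2+o(1)$, so $\|u_t-u_{T-s/4}\|_1\gtrsim1$ for $t$ close to $T$. Since $\partial_tu_{t''}=U_{t'',t}\partial_tu_t$, Step 1 gives $\|u_t-u_{T-s/4}\|_1\prec s\|\partial_tu_t\|_1$. For $t$ away from $T$, it suffices to note that $\|\partial_tu_t\|_1$ is continuous and never zero.

\vip
{\it Step 3.} By \eqref{inv} and the argument of Step 1, it is enough to prove the second bound in the setting of Lemma \ref{long}. Let $\osc\varphi=1$ and $\pi_t(\varphi)=0$. There are $p,q\in\rr$ with $|p|+|q|=1$ such that $\psi=p\varphi+q\chi_t/s\in\cH$. Then $\osc P_{t',t}\psi\prec\Lambda^{1-c}$. By \eqref{inv} and \eqref{conseq},
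$$
|q|/s=|\pi_{t'}(P_{t',t}\psi)|\prec\Lambda^{1-c}/s',
$$
so that $|q|\prec\Lambda^{-c}$. By Step 1, both $|q|\osc P_{t',t}\varphi$ and $|q|\osc P_{t',t}(\chi_t/s)$ are $\prec\Lambda^{1-c}$. Hence so is $|p|\osc P_{t',t}\varphi$, and we conclude since $|p|+|q|=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmPsi}]
Let $s_n=2^{-n}T$, $t_n=T-s_n$ and $\Psi^n_t=P_{t,t_n}\chi_{t_n}$ for $t\le t_n$. At time $t_n$, the difference $\Psi^{n+1}-\Psi^n$ belongs to the kernel of $\pi_{t_n}$ and has oscillation $O(s_n^{1-\delta})$ for every $\delta>0$. By Proposition \ref{lin}, $\osc(\Psi^{n+1}_t-\Psi^n_t)\le C_\delta s^{1-c}s_n^{c-\delta}$, which is summable in $n$. Thus $\Psi^n$ converges, modulo constants, to a solution $\Psi$ with $\pi_t(\Psi_t)=1$ and $\osc\Psi_t\prec s$. By Lemma \ref{smooth},
\begin{equation}\label{dPsi}
\|\nabla^k\Psi_t\|_\infty\prec s^{1-k/2}\qquad(k\ge1).
\end{equation}
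The difference of two such solutions lies in the kernel of $\pi_t$ for all $t$. Its oscillation at a fixed time $t'$ is therefore $O(s^{c-\delta})$, and we get uniqueness by letting $t\to T$.
\end{proof}

\section{Stability of the particle system}\label{secstab}

We write $\tau=\tau_N$ and $\nu_t=\theta\mu^N_t$. For families of random variables, $A\prec B$ means that for each $\delta>0$, $|A|\le N^\delta B$ w.o.p., uniformly over the family. All the times to blow-up used below are larger than $1/N$, so the deterministic bounds of the previous sections hold in this sense. An intersection of polynomially many events, holding w.o.p. uniformly, still holds w.o.p. Any quantity involving $\nu_t$ is understood to be $0$ if $t\ge\tau$.

For $\varphi$ smooth with bounded derivatives and $t_1\le t<\tau$, the It\^o formula gives
\begin{equation}\label{ito}
\la\nu_t,\varphi_t\ra=\la\nu_{t_1},\varphi_{t_1}\ra+\int_{t_1}^t\Big(\Big\la\nu_r,\partial_r\varphi_r+\frac12\Delta\varphi_r\Big\ra+\frac12\la\nu_r\otimes\nu_r,H_{\varphi_r}\ra\Big)\dd r+M_t,
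\end{equation}
where $M_t=\frac\theta N\sum_i\int_{t_1}^t{\bf 1}_{\{r<\tau\}}\nabla\varphi_r(X^{i,N}_r)\cdot\dd B^i_r$. By the exponential martingale inequality,
\begin{equation}\label{mart}
\sup_{[t_1,t]}|M|\prec N^{-1/2}\Big(\int_{t_1}^t\|\nabla\varphi_r\|_\infty^2\dd r\Big)^{1/2}.
\end{equation}
We apply this to $(1+|x|^2)^{1/2}$. Since $f_0$ has all its moments, w.o.p.
\begin{equation}\label{moment}
\la\nu_t,|x|\ra\le N\qquad\hbox{for all }t<\tau\land(T+1).
\end{equation}

The next lemma is essentially contained in \cite{fj} and \cite{ft}. We give the short proof.

\begin{lemma}\label{collision}
Let $N\ge12\theta$ and $3\le k\le N/\theta$. A.s. on $\{\tau<\infty\}$, $\inf_{t<\tau}\min_{|I|=k}R_I(t)=0$.
\end{lemma}

\begin{proof}
This is the definition of $\tau$ when $k=3$. Assume it for some $k$, fix $\e>0$, and let $\sigma$ be the first time at which a set of $k+1$ particles has dispersion at most $\e$. There is $\e'>0$ such that before $\sigma$, if $|I|=k$ and $R_I\le\e'$, the particles of $I$ are at distance at least $\e'$ from the others. In this situation,
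$$
\dd R_I=2\sqrt{R_I}\dd W+\big(d_k+O(\sqrt{R_I})\big)\dd t,\qquad d_k=(k-1)(2-k\theta/N)\ge3 .
$$
So $-\log R_I$ has a negative drift when $R_I$ is small. Let $g\ge0$ be smooth on $(0,\infty)$, equal to $-\log$ near $0$ and to $0$ on $[\e',\infty)$. For some constant $C$, $g(R_I(t))-Ct$ is a local supermartingale on $[0,\sigma\land\tau)$. Hence on $\{\tau<\infty\}$, all the $R_I$ with $|I|=k$ stay away from $0$ before $\sigma\land\tau$. By induction $\sigma<\tau$, and $\e$ is arbitrary.
\end{proof}

For a finite signed measure $w$, we set $d(w)=\sup_{|k|\le N^4}|\hat w(k)|$, where $\hat w(k)=\la w,e^{ik\cdot x}\ra$. We also put $G(x,y)=\exp(-N^4|x-y|^2)$.

\begin{lemma}\label{bilinear}
Let $\nu\ge0$ have mass $\theta$ and first moment at most $N$, let $t\le T-1/N$ and $w=\nu-u_t$. Then
\begin{gather}
\la(\nu+u_t)^{\otimes2},G\ra\lesssim d(w)^2+N^{-1},\label{pairs}\\
|\la w\otimes w,H_\varphi\ra|\lesssim\|\nabla^2\varphi\|_\infty\big(d(w)^2\log N+N^{-1}\big).\label{comm}
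\end{gather}
\end{lemma}

\begin{proof}
The kernel $G$ is positive definite, so the left-hand side of \eqref{pairs} is at most $2\la w^{\otimes2},G\ra+8\la u_t^{\otimes2},G\ra$. The first bracket is a Gaussian average of $|\hat w|^2$ at frequencies of order $N^2$. The second is $O(N^{-4}\|u_t\|_\infty)=O(N^{-2})$. This proves \eqref{pairs}.

Let $\tilde w$ be the convolution of $w$ with the Gaussian of standard deviation $N^{-3}$. Mollifying $H_\varphi$ in both variables changes it by at most
$$
C\|\nabla^2\varphi\|_\infty\min\{1,N^{-3}/|x-y|\}\lesssim\|\nabla^2\varphi\|_\infty(G(x,y)+N^{-1}).
$$
By \eqref{pairs}, it thus suffices to bound $\la\tilde w^{\otimes2},H_\varphi\ra=2\int\tilde wE\cdot\nabla\varphi$, where $E=K\star\tilde w$. Since $-2\pi\tilde wE=\nabla\cdot(E\otimes E-\frac12|E|^2{\rm Id})$, this is at most
$$
C\|\nabla^2\varphi\|_\infty\|E\|_2^2\lesssim\|\nabla^2\varphi\|_\infty\int|\hat w(k)|^2e^{-N^{-6}|k|^2}|k|^{-2}\dd k .
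$$
We bound $|\hat w(k)|$ by $CN|k|$ for $|k|\le N^{-2}$, by $d(w)$ for $N^{-2}\le|k|\le N^4$, and by $2\theta$ otherwise.
\end{proof}

We call {\it admissible} a family of deterministic functions $\psi\in C^\infty_b(\rr^2)$ such that $\osc\psi\prec1$ and $\|\nabla\psi\|_\infty+\|\nabla^2\psi\|_\infty$ is bounded by a fixed power of $N$. For a shift $h\in[-1/2,1/2]$, we set
$$
w^h_t=\nu_t-u_{t+h},\qquad S(t)=T-h-t .
$$

\begin{prop}\label{stab}
Fix $\kappa>0$. Let $h$, $\eta$ and $0\le t_1\le t_2$ be deterministic, with $t_1+h\ge0$,
$$
\eta\ge\max\{N^{-1},N^{-1/2}S(t_1)\}\qquad\hbox{and}\qquad S(t_2)=N^\kappa\eta .
$$
Let $\Gamma\subset\{\tau>t_1\}$ be an event such that ${\bf 1}_\Gamma\la w^h_{t_1},\psi\ra\prec\eta/S(t_1)$ for every admissible family. Then w.o.p., $\Gamma$ implies $\tau>t_2$. Moreover, for $t\in[t_1,t_2]$ and $\psi$ admissible,
$$
{\bf 1}_\Gamma\la w^h_t,\psi\ra\prec\eta/S(t),\qquad\hbox{and}\qquad{\bf 1}_\Gamma\sup_{t\in[t_1,t_2]}S(t)d(w^h_t)\prec\eta .
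$$
The conclusions are uniform in the parameters if the assumption is.
\end{prop}

\begin{proof}
Fix $\delta\in(0,\kappa/4)$. Let $\sigma$ be the first time in $[t_1,t_2]\cap[0,\tau)$ at which $d(w^h_t)\ge N^\delta\eta/S(t)$, with $\sigma=\infty$ if there is none.

\vip
{\it Step 1.} Fix $t\in[t_1,t_2]$ and $\psi$ admissible, and put $\varphi_r=P_{r+h,t+h}\psi$. We subtract from \eqref{ito} the same identity for $u$. The linear terms cancel, so that on $\{t<\tau\}$,
\begin{equation}\label{key}
\la w^h_t,\psi\ra=\la w^h_{t_1},\varphi_{t_1}\ra+M_t+\frac12\int_{t_1}^t\la w^h_r\otimes w^h_r,H_{\varphi_r}\ra\dd r .
\end{equation}
Let $k\in\{1,2\}$. If $t-r\le\lambda(r+h)^2$, then $\|\nabla^k\varphi_r\|_\infty\lesssim\min\{(t-r)^{-k/2},N^C\}$ by Lemma \ref{smooth}. Otherwise, Proposition \ref{lin} and Lemma \ref{smooth} give $\|\nabla^k\varphi_r\|_\infty\prec S(r)^{1-k/2}/S(t)$. Hence
\begin{equation}\label{ints}
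\int_{t_1}^t\|\nabla\varphi_r\|_\infty^2\dd r\prec\frac{S(t_1)^2}{S(t)^2},\qquad
\int_{t_1}^t\frac{\|\nabla^2\varphi_r\|_\infty}{S(r)^2}\dd r\prec\frac1{S(t)^2}.
\end{equation}
The family $\varphi_{t_1}S(t)/S(t_1)$ is admissible, so the first term of \eqref{key} is $\prec\eta/S(t)$ on $\Gamma$. By \eqref{mart} and \eqref{ints}, $M_t\prec N^{-1/2}S(t_1)/S(t)\le\eta/S(t)$. For the last term, we use \eqref{moment}, \eqref{comm}, \eqref{ints} and the bound $N^{-1}\le(\eta/S(r))^2$. On $\{t\le\sigma\}$, it is $\prec N^{2\delta}\eta^2/S(t)^2\le\eta/S(t)$. We have shown that
\begin{equation}\label{onetest}
{\bf 1}_{\Gamma\cap\{t\le\sigma\}}\la w^h_t,\psi\ra\prec\eta/S(t).
\end{equation}

{\it Step 2.} We apply \eqref{onetest} to $\cos(k\cdot x)$ and $\sin(k\cdot x)$, with $(t,k)$ in a grid of mesh $N^{-20}$ of $[t_1,t_2]\times B(0,N^4)$ starting at time $t_1$. By \eqref{ito}, \eqref{mart} and \eqref{moment}, w.o.p. $\hat w^h_t(k)$ varies by less than $1/N$ on each cell of the grid, before $\tau$. So w.o.p. on $\Gamma$, we have $d(w^h_t)\le N^{\delta/2}\eta/S(t)$ for all $t\in[t_1,t_2\land\sigma]$ with $t<\tau$. By continuity, $\sigma=\infty$. Since $\delta$ is arbitrary, both estimates follow.

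\vip
{\it Step 3.} By \eqref{pairs}, w.o.p. on $\Gamma$, we have $\la\nu_t^{\otimes2},G\ra\lesssim N^{-\kappa}+N^{-1}$ for all $t\in[t_1,t_2]$ with $t<\tau$. A set of $\lfloor N/\theta\rfloor$ particles with dispersion less than $N^{-4}$ would make this bracket larger than a positive constant. On $[0,t_1]$, the dispersions of such sets stay away from $0$ because $\tau>t_1$. Lemma \ref{collision} implies that $\tau>t_2$.
\end{proof}

\section{The explosion time}\label{secexp}

We begin with the test functions that force the explosion. Let
$$
\phi(x)=\frac{|x|^2}{(1+|x|^2)^2},\qquad\chi(x)=\frac1{1+|x|^2}+\phi(x)=1-\frac{|x|^4}{(1+|x|^2)^2}.
$$
For $x\ne y$, we have
\begin{equation}\label{point}
\Big|\frac12\Delta\phi-2\chi\Big|+|\Delta\chi|\lesssim\phi,\qquad
|H_\phi(x,y)+2\chi(x)\chi(y)|+|H_\chi(x,y)|\lesssim\phi(x)+\phi(y).
\end{equation}
The first bound is clear. For the second, assume that $|x|\le|y|$. If $|y|\le2$, we use that $\nabla^2\phi=2{\rm Id}+O(|x|^2)$ and $\nabla^2\chi=O(|x|^2)$. If $|x|\ge1$, all the terms are $O(|x|^{-4})$. In the remaining case, they are $O(|x|/|y|+|y|^{-2})$, hence $O(|x|^2+|y|^{-2})$.

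We put $\phi_R=\phi((\cdot-x_*)/R)$ and $\chi_R=\chi((\cdot-x_*)/R)$. Writing $u_T=2\delta_{x_*}+u^*$, we also set
$$
e(R)=\int_{\rr^2}\frac{u^*(\dd x)}{1+|x-x_*|^2/R^2}.
$$
This measures the excess of mass at scale $R$.

\begin{lemma}\label{excess}
Let $0<p<q$. There are radii $R=R_N$ with $R^2\in[N^{-q},N^{-p}]$ such that $e(R)=N^{-o(1)}$, $\la u_T,\chi_R\ra\ge2+e(R)$ and $\la u_T,\phi_R\ra=o(e(R))$.
\end{lemma}

\begin{proof}
The second property holds for every $R$. Let $J=\la u_t,\phi_R\ra$ and $m=\la u_t,\chi_R\ra$. By \eqref{point},
$$
R^2J'=m(2-m)+O(J),\qquad R^2m'=O(J).
$$
At time $T$, $J+|m-2|\le3e(R)$. The Gronwall lemma, applied backward in time, gives $J(T-R^2)\lesssim e(R)$. At time $T-R^2$, the bubble has scale $\lambda\le R$, and its center is within $O(R^2)$ of $x_*$ by Lemma \ref{asrad}. So $J(T-R^2)\gtrsim\lambda^2/R^2=\ell(R^2)$. Therefore $\ell(R^2)\lesssim e(R)\le\theta$, and $\log e(R)=o(|\log R|)$ as $R\to0$.

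Finally, $Re'(R)=2\la u_T,\phi_R\ra$. So the average of $\la u_T,\phi_R\ra/e(R)$ with respect to $\dd R/R$, over the given range, tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\it Step 1.} By the Hoeffding inequality, $\la w^0_0,\psi\ra\prec N^{-1/2}$ for admissible $\psi$. So Proposition \ref{stab} applies with $t_1=h=0$ and $\eta=(1\lor T)N^{-1/2}$, for any $\kappa\in(0,1/2)$. This proves (iii).

\vip
{\it Step 2.} We identify the shift. Put $s_1=N^{-1/4}$ and $t_1=T-s_1$, so that $\tau>t_1$ w.o.p. Let
$$
A=\la\mu^N_{t_1}-f_{t_1},\Psi_{t_1}\ra .
$$
We use \eqref{key} on $[0,t_1]$ with $\varphi=\Psi$. By \eqref{dPsi}, \eqref{comm} and Step 1, the quadratic term is $\prec N^{-1}/s_1$. By \eqref{mart} and \eqref{dPsi}, the part of $Z_N$ coming from $[t_1,T]$ is $\prec N^{-1/2}s_1$. Hence
\begin{equation}\label{AZ}
A-Z_N\prec N^{-3/4}\qquad\hbox{and}\qquad A\prec N^{-1/2}.
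\end{equation}

Now let $\psi$ be admissible and $\psi'=\psi-\pi_{t_1}(\psi)\Psi_{t_1}$. Since $\pi_{t_1}(\psi)\prec1/s_1$, the family $\psi'$ is admissible, and $\pi_{t_1}(\psi')=0$. We use \eqref{key} on $[0,t_1]$ for $\psi'$. By the second bound of Proposition \ref{lin} and Lemma \ref{smooth},
$$
\osc\varphi_0\prec s_1^{c-1},\qquad\int_0^{t_1}\|\nabla\varphi_r\|_\infty^2\dd r\prec s_1^{2c-2}.
$$
So the initial term and the martingale are $\prec N^{-1/2}s_1^{c-1}$. By \eqref{ints} and Step 1, the quadratic term is $\prec N^{-1}s_1^{-2}=N^{-1/2}$. Therefore
\begin{equation}\label{tangent}
\la w^0_{t_1}-A\,\partial_tu_{t_1},\psi\ra=\la w^0_{t_1},\psi'\ra\prec N^{-1/4-c/4}.
\end{equation}

{\it Step 3.} We bound $\tau$ from below. For $h\in N^{-1}\mathbb Z$ with $|h|\le N^{-7/16}$, let
$$
\Gamma_h=\{\tau>t_1,\ |A-h|\le1/N\}.
$$
By \eqref{AZ}, w.o.p. one of these polynomially many events occurs. By \eqref{conseq},
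$$
\|u_{t_1+h}-u_{t_1}-h\,\partial_tu_{t_1}\|_1\prec h^2/s_1^2\le N^{-3/8}.
$$
Since $c\le1/2$, \eqref{tangent} gives ${\bf 1}_{\Gamma_h}\la w^h_{t_1},\psi\ra\prec N^{-1/4-c/4}$, uniformly in $h$. So Proposition \ref{stab} applies from time $t_1$, with $\eta=N^{-1/2-c/4}$ and $\kappa=c/8$. Setting
$$
s_2=N^{-1/2-c/8},\qquad t_2=T-h-s_2,
$$
we conclude that w.o.p. $\Gamma_h$ implies $\tau>t_2$, and that for admissible $\psi$,
\begin{equation}\label{last}
{\bf 1}_{\Gamma_h}\la\nu_{t_2}-u_{T-s_2},\psi\ra\prec N^{-c/8}.
\end{equation}

{\it Step 4.} We bound $\tau$ from above. Let $R$ be given by Lemma \ref{excess} with $p=1/2+c/32$ and $q=1/2+c/16$, and let $e=e(R)$. We show that w.o.p. $\Gamma_h$ implies $\tau\le t_2+R^2$.

On $\Gamma_h\cap\{\tau>t_2+R^2\}$, we set, for $r\in[0,1]$,
$$
J_r=\la\nu_{t_2+rR^2},\phi_R\ra,\qquad m_r=\la\nu_{t_2+rR^2},\chi_R\ra .
$$
The integrals of $\phi_R$ and $\chi_R$ against $u_{T-s_2}-u_T$ are $O(s_2/R^2)=O(N^{-c/16})$. Since $e=N^{-o(1)}$, \eqref{last} and Lemma \ref{excess} show that w.o.p., $J_0=o(e)$ and $m_0\ge2+e-o(e)$.

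We now use \eqref{ito} and \eqref{point}. The martingales are $\prec N^{-1/2}$ by \eqref{mart}. The diagonal, where \eqref{point} does not apply, has $\nu_t\otimes\nu_t$-mass $\theta^2/N$ for a.e. $t$. So there is a deterministic $\iota=o(e)$ such that w.o.p., for all $r\in[0,1]$,
$$
J_r\le\iota+\int_0^r\big(m_{r'}(2-m_{r'})+CJ_{r'}\big)\dd r',\qquad
m_r\ge2+e-\iota-C\int_0^rJ_{r'}\dd r'.
$$
As long as $m\ge2+e/2$, we have $m(2-m)\le-e$. Then $J=O(\iota)$ by the Gronwall lemma, whence $m\ge2+e-O(\iota)$. By continuity, this remains true on $[0,1]$. But then $J_1\le O(\iota)-e<0$, which is impossible.

\vip
By Steps 3 and 4, w.o.p. $|\tau-T+A|\le s_2+R^2+1/N$. Together with \eqref{AZ}, this proves (ii) with $\gamma=c/40$.

\vip
{\it Step 5.} We prove (i). Write $\sqrt NZ_N=V_N+W_N$, where $V_N=\sqrt N\la\mu^N_0-f_0,\Psi_0\ra$. The classical central limit theorem applies to $V_N$. The variable $W_N$ is the terminal value of a continuous martingale starting from $0$, with bracket
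$$
\int_0^{T\land\tau}\la\mu^N_t,|\nabla\Psi_t|^2\ra\dd t .
$$
This bracket is bounded uniformly in $N$. By Step 1, it converges in probability to $\Sigma_1^2=\int_0^T\la f_t,|\nabla\Psi_t|^2\ra\dd t$. Using the exponential martingale, we deduce that for all $\alpha\in\rr$,
$$
\E[e^{i\alpha(V_N+W_N)}]=e^{-\alpha^2\Sigma_1^2/2}\,\E[e^{i\alpha V_N}]+o(1).
$$
With (ii), this gives the convergence in law. Finally $\Sigma_1>0$, because $f_t$ is positive for $t\in(0,T)$ and $\Psi_t$ is not constant, as $\pi_t(\Psi_t)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdiff}]
Let $g$ be the solution starting from $g_0$. We set $N=\lfloor\e^{-2}\rfloor$, $\nu_t=\theta g_t$ and $\tau=T(g_0)$. Then \eqref{ito} holds with $M=0$, \eqref{moment} holds, and $|\la w^0_0,\psi\ra|\lesssim N^{-1/2}\osc\psi$. Moreover, $\nu_t\otimes\nu_t$ does not charge the diagonal.

The only other property of the particles used above is Lemma \ref{collision}, in Step 3 of the proof of Proposition \ref{stab}. Here, if $\la\nu_t^{\otimes2},G\ra$ is small, then all the balls of radius $N^{-2}$ have mass less than $\e_0$, and the $\e$-regularity theorem prevents blow-up. So Proposition \ref{stab} and Steps 1--4 of the proof of Theorem \ref{main} hold deterministically, uniformly in $g_0$, with $Z_N=\la g_0-f_0,\Psi_0\ra$. They give $|T(g_0)-T+Z_N|\le N^{-1/2-\gamma}$ for $\e$ small.
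\end{proof}

\appendix
\section{A Liouville lemma}

We write $\la x\ra=(1+|x|^2)^{1/2}$. Recall that $K\star Q=\frac12\nabla\log Q=-2x\la x\ra^{-2}$.

\begin{lemma}\label{liouville}
Let $Z$ be continuous and non-radial on $(-\infty,0]\times\rr^2$, with $|Z|\lesssim\la x\ra^{-1/2}$ and $\int Z_t\zeta=0$ for all $t$. Assume that, in the sense of distributions,
$$
\partial_tZ=\frac12\Delta Z-\nabla\cdot(Z\,K\star Q+QE),\qquad E=\int\big(K(x-y)-K(-y)\big)Z_t(y)\dd y-\beta(t),
$$
where $\beta$ is bounded. Then $Z=0$.
\end{lemma}

\begin{proof}
{\it Step 1.} We first improve the decay. The equation can be written
$$
\partial_tZ=\cA Z+4\pi QZ-\nabla Q\cdot E,\qquad\cA=\frac12\la x\ra^{-4}\nabla\cdot(\la x\ra^4\nabla).
$$
By Grigor'yan-Saloff-Coste \cite{gs}, $\rr^n$ with the weight $\la x\ra^\alpha$ satisfies the parabolic Harnack inequality when $\alpha>-n$. So the kernel of $e^{h\cA}$ with respect to $\la y\ra^4\dd y$ is at most $Ch^{-1}(\la x\ra^2+h)^{-2}e^{-|x-y|^2/(Ch)}$. Integrating, we get
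\begin{equation}\label{semi}
e^{h\cA}\la\cdot\ra^{-p}(x)\le C_p(\la x\ra^2+h)^{-p/2}\qquad\hbox{for }0<p<6 .
\end{equation}
Since $|E|\lesssim\la x\ra^{1/2}$, the source term is $O(\la x\ra^{-9/2})$. The Duhamel formula from time $-\infty$ gives $|Z|\lesssim\la x\ra^{-5/2}$. In particular $|K\star Z|\lesssim\la x\ra^{-1}$, and
$$
\partial_tZ=\cL_QZ+b'(t)\cdot\nabla Q
$$
for some Lipschitz function $b$.

\vip
{\it Step 2.} We test this equation against $x_i\chi_0(x/A)$, for $A$ large. The Hessian of this function is $O(1/A)$, and its integral against $Z$ is $O(A^{1/2})$. We find $|b(t)-b(t-h)|\lesssim A^{1/2}+h/A$, whence $|b(t)-b(t-h)|\lesssim(1+h)^{1/3}$.

Fix $t_1\le0$. Since $\cL_Q\partial_iQ=0$, the function $\tilde Z=Z-(b(t)-b(t_1))\cdot\nabla Q$ solves
$$
\partial_t\tilde Z=\cA\tilde Z+4\pi Q\tilde Z-\nabla Q\cdot K\star\tilde Z .
$$
At time $t_1-h$, the source term is $O((1+h)^{1/3}\la x\ra^{-6})$. By \eqref{semi}, $e^{h\cA}\tilde Z_{t_1-h}\to0$ as $h\to\infty$. The Duhamel formula and \eqref{semi} with $p=71/12$ give $|Z_{t_1}|=|\tilde Z_{t_1}|\lesssim\la x\ra^{-13/4}$, uniformly in $t_1$. By local parabolic regularity, $\nabla Z$ satisfies the same bound.

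\vip
{\it Step 3.} Let $\Phi=Z/(2Q)+\log|\cdot|\star Z$ and $\mathcal E=\int Z\Phi$. By Step 2, $|\Phi|+|\nabla\Phi|\lesssim\la x\ra^{3/4}$, and $\mathcal E$ is bounded. We have $\cL_QZ=\nabla\cdot(Q\nabla\Phi)$. Also $\int\Phi\nabla Q=0$, because $\frac12\log Q+\log|\cdot|\star Q$ is constant. Hence
$$
\mathcal E'=-2\int Q|\nabla\Phi|^2 .
$$
So $\int Q|\nabla\Phi|^2\to0$ along some sequence $t_n\to-\infty$. The Poincar\'e inequality on balls, the bounds on $Z$ and $\Phi$, and $\int Z=0$ imply that $\mathcal E(t_n)\to0$. As $\mathcal E$ is nonincreasing, $\mathcal E\le0$ at all times.

The stereographic projection maps $Q\dd x$ to a multiple of the uniform measure on the sphere. Expanding $Z/Q=\sum_{l\ge1}Y_l$ in spherical harmonics, we have
$$
\mathcal E=\sum_{l\ge1}\Big(\frac12-\frac1{l(l+1)}\Big)\int QY_l^2 .
$$
Thus $Z/Q=Y_1$, which means that $Z_t$ is a linear combination of $\partial_1Q$, $\partial_2Q$ and $\nabla\cdot(xQ)$. The last function does not appear because $Z$ is non-radial. The first two do not appear because $\int Z_t\zeta=0$.
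\end{proof}

\begin{thebibliography}{99}

\bibitem{bgt} N. H. Bingham, C. M. Goldie, J. L. Teugels, {\it Regular variation}, Cambridge University Press, 1987.

\bibitem{bjw} D. Bresch, P.-E. Jabin, Z. Wang, Mean field limit and quantitative estimates with singular attractive kernels, Duke Math. J. 172 (2023).

\bibitem{bc} F. Buseghin, C. Collot, Classification of the dynamics of radial solutions to the 2D parabolic-elliptic Keller-Segel system, arXiv:2606.20870.

\bibitem{clw} H. Chen, J.-M. Li, K. Wang, Blow up analysis for Keller-Segel system, arXiv:2210.12299.

\bibitem{crs} A. Chodron de Courcel, M. Rosenzweig, S. Serfaty, The attractive log gas: stability, uniqueness, and propagation of chaos, preprint (2023).

\bibitem{cgmn} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, Refined description and stability for singular solutions of the 2D Keller-Segel system, Comm. Pure Appl. Math. 75 (2022).

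\bibitem{cz} C. Collot, K. Zhang, On the stability of type I self-similar blowups for the Keller-Segel system in three dimensions and higher, arXiv:2406.11358.

\bibitem{ddd} J. D\'avila, M. del Pino, J. Dolbeault, M. Musso, J. Wei, Existence and stability of infinite time blow-up in the Keller-Segel system, arXiv:1911.12417.

\bibitem{eky} L. Erd\H os, A. Knowles, H.-T. Yau, Averaging fluctuations in resolvents of random band matrices, Ann. Henri Poincar\'e 14 (2013).

\bibitem{fj} N. Fournier, B. Jourdain, Stochastic particle approximation of the Keller-Segel equation and two-dimensional generalization of Bessel processes, Ann. Appl. Probab. 27 (2017).

\bibitem{ft} N. Fournier, Y. Tardy, Collisions of the supercritical Keller-Segel particle system, arXiv:2110.08490.

\bibitem{fg} T. Franco, P. Groisman, A particle system with explosions: law of large numbers for the density of particles and the blow-up time, arXiv:1207.1574.

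\bibitem{gs} A. Grigor'yan, L. Saloff-Coste, Stability results for Harnack inequalities, Ann. Inst. Fourier 55 (2005).

\bibitem{hv} M. A. Herrero, J. J. L. Vel\'azquez, Singularity patterns in a chemotaxis model, Math. Ann. 306 (1996).

\bibitem{m} N. Mizoguchi, Refined asymptotic behavior of blowup solutions to a simplified chemotaxis system, Comm. Pure Appl. Math. 75 (2022).

\bibitem{n} T. Nagai, Blowup of nonradial solutions to parabolic-elliptic systems modeling chemotaxis in two-dimensional domains, J. Inequal. Appl. 6 (2001).

\bibitem{ort} C. Olivera, A. Richard, M. Toma\v sevi\'c, Quantitative particle approximation of nonlinear Fokker-Planck equations with singular kernel, Ann. Sc. Norm. Super. Pisa Cl. Sci. 24 (2023).

\bibitem{rs} P. Rapha\"el, R. Schweyer, On the stability of critical chemotactic aggregation, Math. Ann. 359 (2014).

\bibitem{s} S. Serfaty, Mean field limit for Coulomb-type flows, with an appendix with M. Duerinckx, Duke Math. J. 169 (2020).

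\bibitem{su} T. Suzuki, {\it Free energy and self-interacting particles}, Birkh\"auser, 2005.

\bibitem{t} Y. Tardy, Weak convergence of the empirical measure for the Keller-Segel model in both subcritical and critical cases, arXiv:2205.04968.

\bibitem{t2} Y. Tardy, Existence, uniqueness, Feller property and Dirichlet form of the Keller-Segel particle system up to blow up, arXiv:2611.08207.

\bibitem{wzz} Z. Wang, X. Zhao, R. Zhu, Gaussian fluctuations for interacting particle systems with singular kernels, Arch. Ration. Mech. Anal. 247 (2023).

\end{thebibliography}
\end{document}
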